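\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem*{red}{Reduced Main Theorem}
\newtheorem*{kl1}{Key Lemma 1}
\newtheorem*{kl2}{Key Lemma 2}
\newtheorem*{kl3}{Key Lemma 3}
\newtheorem*{kl4}{Key Lemma 4}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Polynomial Siegel disks are Jordan domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Siegel disk of a polynomial is a Jordan domain, that its boundary contains a critical point exactly when the rotation number is a Herman number, and that for a fixed rotation number the boundary depends continuously on the polynomial. The proof combines the a priori bounds of Dudko, Luo and Zhang with an explicit quasiconformal model of the disk and a maximum principle in parameter space.
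\end{abstract}

\maketitle

\section{Introduction}

A conjecture of Douady and Sullivan says that a Siegel disk of a rational map is bounded by a Jordan curve \cite{Do1}. A related problem is to decide when the boundary contains a critical point \cite{He}. For rotation numbers of bounded type the boundary is a quasicircle through a critical point \cite{Do2,Za,Sh,Zh1}. Petersen and Zakeri \cite{PZ} obtained a Jordan curve through the critical point for quadratic polynomials whose rotation number $[a_1,a_2,\dots]$ satisfies $\log a_n=O(\sqrt n)$, and Zhang \cite{Zh2} extended this to all degrees. That class has full measure, but it misses many Diophantine numbers. For quadratic polynomials of high type both problems were solved by Cheraghi \cite{Cg1} and by Shishikura and Yang \cite{SY}. For Herman numbers, a critical point on the boundary was found for polynomials with at most two finite critical values \cite{He,CR}. Some global hypothesis is needed, since the boundary can fail to be locally connected for a germ \cite{Ch}.

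Dudko and Lyubich \cite{DL} found a priori bounds for quadratic Siegel disks which are uniform in the rotation number; see \cite{Li} for some consequences. Dudko, Luo and Zhang \cite{DLZ} extended the bounds to polynomials with all critical points on the boundary of the disk. Using a reduction due to Buff, Ch\'eritat and Roesch \cite{BCR}, they deduced that the rotation number of a polynomial Siegel disk is always a Brjuno number. The topology of the disk is left open there as Conjecture~III. We prove the assertions of that conjecture about the boundary of the Siegel disk. Let $\mathcal H$ be the set of Herman numbers, whose definition is recalled in \S8.

\begin{main}
Let $D$ be a Siegel disk of period $p$ and rotation number $\theta$ of a polynomial $f$ of degree at least two.
\begin{itemize}
\item[(1)] $D$ is a Jordan domain.
\item[(2)] $\partial D$ contains a critical point of $f^p$ if and only if $\theta\in\mathcal H$.
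\item[(3)] Fix $\theta$ and $d$, and let $f$ vary among the polynomials of degree between $2$ and $d$ with $f(0)=0$ and $f'(0)=e^{2\pi i\theta}$. Then the normalized Riemann map $\overline\D\to\overline D$ of the Siegel disk at $0$ depends continuously on $f$ in the uniform norm.
\end{itemize}
\end{main}

Thus the arithmetic hypothesis of \cite{Zh2} can be dropped for the Jordan property and for continuity, and replaced by the optimal one for the critical point. We do not obtain the conjecture for rational maps, where the a priori bounds are not available. The proof depends on the recent preprints \cite{DLZ} and \cite{BCR} through Theorems~\ref{outer}, \ref{rigid} and \ref{brjuno}, which we quote and do not reprove.

Here is the idea. Following \cite{Zh2}, we approximate $\theta$ by numbers of bounded type and use a maximum principle to pass to polynomials with all critical points on $\partial D$. For these, the bounds of \cite{DLZ} determine the conformal welding of $\partial D$ up to a uniformly quasisymmetric map. The surgery of \cite{PZ,Zh2} would now require a degenerate Beltrami coefficient to be integrable, and this is the source of their arithmetic condition. Instead we absorb each large $a_{k+1}$ into an explicit univalent map $Y_k$, which comes from a polynomial lemniscate and has period exactly $1/q_k$. The linearizing map is then $Y_0\circ Y_1\circ\cdots$ followed by a uniformly quasiconformal map. Finally, an upper bound for distances and a lower bound for heights in this composition obey the same recursion, up to constants which turn out not to matter. This gives a modulus of continuity.

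Describing a Siegel disk by an infinite composition of changes of coordinates is the method of \cite{Cg1,Cg2,SY}, and it is suggested in \cite{DLZ} that the quadratic bounds should be compared with Cheraghi's model. Our maximum principle follows the chain of slices of \cite{Zh2} and the induction of \cite{BCR}, who treat the conformal radius. The link between Blaschke products and lemniscates is taken from \cite{EKS}.

In \S2 we state a reduced version of the Main Theorem and derive it from four key lemmas. In \S3 we deduce the Main Theorem. The key lemmas are proved in \S\S4--7. The Appendix, \S8, collects the remaining results that we quote.

\section{Outline of the proof}

We write $\D$, $\HH$ and $\HH^-$ for the unit disk and the upper and lower half-planes. Fix $d\ge3$, put $m=d-1$, and fix a Brjuno number $\theta=[a_1,a_2,\dots]$. The constants $C,c>0$, and those implicit in $\asymp$, depend only on $d$ and $\theta$. Let
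$$\theta_N=[a_1,\dots,a_N,1,1,1,\dots].$$
If $p_k/q_k$ are the convergents of an irrational number $\alpha$, with $q_0=1$, we put $\beta_k=|q_k\alpha-p_k|$ and $\beta_{-1}=1$. Then
\begin{equation}\label{cf}
\frac1{2q_{k+1}}\le\beta_k\le\frac1{q_{k+1}},\qquad q_{k+2}\ge2q_k,\qquad \sum_{j\ge k}\frac1{q_j}\le\frac4{q_k}.
\end{equation}
These symbols refer to $\theta_N$ until the end of \S6, and to $\theta$ in \S7. The denominators agree for $k\le N$.

For a Brjuno number $\alpha$ and $b\in\C^m$ let
$$f_b(z)=e^{2\pi i\alpha}\int_0^z\prod_{j=1}^m(1-b_j\zeta)\,d\zeta .$$
Its critical points are the points $c_j=1/b_j$ with $b_j\ne0$. Let $D_b$ be its Siegel disk at $0$, of conformal radius $r(b)$, with $r(0)=\infty$. Let $h_b:r(b)\D\to D_b$ be the linearizing map with $h_b'(0)=1$. We add the index $\alpha$ when necessary. We have $r(sb)=r(b)/|s|$, and $r$ is continuous by Theorem~\ref{radius}. The Taylor coefficients of $h_b$ are polynomials in $b$, so $h_b(z)$ is holomorphic in $b$ where $r(b)>|z|$. Put
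$$\mathcal K_\alpha=\{b: r(b)\ge1\},\qquad
\Pi_\alpha=\{b: r(b)=1,\ b_j\neq0\text{ and }c_j\in\partial D_b\text{ for all }j\}.$$
The set $\mathcal K_\alpha$ is compact, since $|b_j|\le4$ on it by Koebe's theorem.

\begin{red}
{\rm(1)} For every $\varepsilon>0$ there is $\delta>0$ such that for all $z,z'\in\D$ with $|z-z'|\le\delta$,
$$\limsup_{N\to\infty}\ \sup_{b\in\mathcal K_{\theta_N}}|h_{\theta_N,b}(z)-h_{\theta_N,b}(z')|\le\varepsilon .$$
{\rm(2)} If $\theta\notin\mathcal H$, there is $\delta>0$ such that for all $z\in\D$ and all $j$,
$$\liminf_{N\to\infty}\ \inf_{b\in\mathcal K_{\theta_N}}|1-b_jh_{\theta_N,b}(z)|\ge\delta .$$
\end{red}

The order of the quantifiers matters: $z$ and $z'$ are fixed before $N\to\infty$. The first key lemma reduces the problem to $\Pi_{\theta_N}$.

\begin{kl1}
Let $\alpha$ be of bounded type and let $F$ be holomorphic near $\mathcal K_\alpha$. Then $\sup_{\mathcal K_\alpha}|F|=\sup_{\Pi_\alpha}|F|$.
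\end{kl1}

Let $b\in\Pi_{\theta_N}$. Then $\partial D_b$ is a Jordan curve by Theorem~\ref{bounded}. Put $\phi(z)=h_b(e^{2\pi iz})$ on $\overline\HH$, and choose $\mathbf t=(t_1,\dots,t_m)\in\R^m$ with $\phi(t_j)=c_j$. Let $\psi:\HH^-\to\C\setminus\overline{D_b}$ be a universal covering with deck group $\Z$, extended continuously to $\R$. The \emph{welding} of $b$ is an increasing homeomorphism $w$ of $\R$ with
$$\phi=\psi\circ w\ \text{ on }\R,\qquad w(t+1)=w(t)+1 .$$
For $k\ge0$ put
$$\Sigma_k=\{t_1,\dots,t_m\}+\tfrac1{q_k}\Z,\qquad
\kappa_k(t)=\bigl(1+q_{k+1}\dist(t,\Sigma_k)\bigr)^{-2},\qquad \nu_k=\kappa_k\,dt .$$
Fix an integer $L\ge\max(10,\lambda)$, where $\lambda$ is the constant in Theorem~\ref{outer}. We say that an increasing homeomorphism $v$ of $\R$ has \emph{saddle-node geometry} if, for all $k\ge0$ and all intervals $J\subset I$,
\begin{equation}\label{SN}
\frac{|v(J)|}{|v(I)|}\asymp\frac{\nu_k(J)}{\nu_k(I)}
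\qquad\text{whenever }\ |J|\ge\frac L{q_{k+1}}\ \text{ and }\ |I|\le\frac{4L}{q_k}.
\end{equation}

\begin{kl2}
The welding of every $b\in\Pi_{\theta_N}$ has saddle-node geometry, with constants independent of $N$ and $b$.
\end{kl2}

In \S6 we construct a univalent map $\Phi=\Phi_{N,\mathbf t}$ on a neighborhood of $\overline\HH$. It commutes with $z\mapsto z+1$ and depends only on $\theta_N$ and $\mathbf t$.

\begin{kl3}
There is $K$ such that for all $N$ and all $b\in\Pi_{\theta_N}$ we have $\phi=\Psi\circ\Phi_{N,\mathbf t}$ on $\overline\HH$, for some $K$-quasiconformal homeomorphism $\Psi:\C/\Z\to\C^*$.
\end{kl3}

\begin{kl4}
The following hold uniformly in $\mathbf t$.
\begin{itemize}
\item[(1)] $|\Phi(z)-z|\le C$ on $\overline\HH$.
\item[(2)] For every $\varepsilon>0$ there is $\delta>0$ with this property. If $z,z'\in\HH$ and $\im z$, $\im z'$, $|z-z'|$ are at most $\delta$, then $|\Phi(z)-\Phi(z')|\le\varepsilon$ for all $N\ge N_0(z,z')$.
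\item[(3)] If $\theta\notin\mathcal H$, there is $\delta>0$ such that $\dist(\Phi(z),\Phi(t_j)+\Z)\ge\delta$ for all $z\in\HH$, all $j$ and all $N\ge N_0(z)$.
\end{itemize}
\end{kl4}

\begin{proof}[Proof of the Reduced Main Theorem]
Apply Key Lemma 1 to the functions $h_b(z)-h_b(z')$ and $1/(1-b_jh_b(z))$ of $b$. The second is holomorphic because $D_b$ contains no critical point. So we may replace $\mathcal K_{\theta_N}$ by $\Pi_{\theta_N}$.

The map $\Psi$ of Key Lemma 3 sends the upper end of the cylinder to $0$, and it sends the bounded point $\Phi(i)$ to $h_b(e^{-2\pi})$, which stays in a compact subset of $\C^*$. Hence the maps $\Psi$ lie in a compact family of homeomorphisms. By Key Lemma 4(1), $\Phi(\{0\le\im z\le1\})$ stays in a compact part of the cylinder. Now (1) follows from Key Lemma 4(2) when $z,z'$ are near the unit circle, and from Koebe's distortion theorem otherwise. Since $c_j=\Psi(\Phi(t_j))$, (2) follows from Key Lemma 4(3).
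\end{proof}

\section{Proof of the Main Theorem}

After passing to an iterate and translating, $D$ is fixed and centered at $0$. By Theorem~\ref{brjuno}, $\theta$ is a Brjuno number. Choose $d\ge\max(3,\deg f)$. Then $f=f_{\theta,b}$ with $b\ne0$, and after rescaling $r_\theta(b)=1$. Write $h=h_{\theta,b}$.

Put $b^N=r_{\theta_N}(b)\,b\in\mathcal K_{\theta_N}$. By Theorem~\ref{radius}, $b^N\to b$. The normalized univalent maps $h_{\theta_N,b^N}$ converge to $h$ coefficientwise, hence locally uniformly on $\D$. By the Reduced Main Theorem, $h$ is uniformly continuous on $\D$, with a modulus that depends only on $d$ and $\theta$. So $h$ extends continuously to $\overline\D$.

Suppose that $h(z)=h(sz)$ with $|z|=|s|=1$. Applying the iterates of $f$, we get the same identity on a dense subset of the circle, and therefore on $\overline\D$. As $h$ is univalent, $s=1$. Thus $\partial D$ is a Jordan curve, which is (1).

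If $\theta\in\mathcal H$, then $\partial D$ contains a critical point by (1) and Theorem~\ref{ghys}. If $\theta\notin\mathcal H$, the Reduced Main Theorem gives $|1-b_jh|\ge\delta$ on $\D$, so no $c_j$ lies in $\overline D$. This is (2).

For (3), let $f_{b^n}\to f_b$, with the critical points labeled so that $b^n\to b$. Then $r(b^n)\to r(b)$ by Theorem~\ref{radius}. The Riemann maps $z\mapsto h_{b^n}(r(b^n)z)$ converge locally uniformly, and we have just seen that they have a common modulus of continuity. So they converge uniformly on $\overline\D$. \qed

\section{Proof of Key Lemma 1}

We may assume that $F$ vanishes on the coordinate hyperplanes. Indeed, the general case follows by applying this one to $b_1\cdots b_mF^n$ and taking $n$-th roots, since the points with $b_1\cdots b_m\ne0$ are dense in $\mathcal K_\alpha$. Define a continuous function on $\mathbb P^{m-1}$ by
$$u[b]=\max_{|s|=r(b)}|F(sb)| .$$
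Then $\max u=\sup_{\mathcal K_\alpha}|F|$. Fix $M$ with $0<M<\max u$. We must find a parameter with $u>M$ at which all the $c_j$ lie on $\partial D$.

Let $\mathcal X=\{[b]:b_1\cdots b_m\ne0\}$. A \emph{slice} is the normalization of an irreducible closed algebraic curve in $\mathcal X$. It is a connected noncompact Riemann surface, and $u\to0$ at its ends. As $\dim\mathcal X=m-1$, a point satisfying at most $m-2$ algebraic equations lies on a slice on which they hold. On a slice we normalize $b_1=1$ and write $f_x$, $D_x$.

\begin{lem}\label{sub}
If on an open subset of a slice there is a holomorphic function $z(x)$ with $z(x)\in\partial D_x$, then $u$ is subharmonic there.
\end{lem}

\begin{proof}
Let $\xi(x)=h_x^{-1}(z(x))$, so that $|\xi|=r$. By equidistribution,
$$\xi(x)=\lim_{n\to\infty}\frac1n\sum_{l<n}e^{-2\pi il\alpha}f_x^l(z(x)).$$
The averages are holomorphic and locally bounded, so $\xi$ is holomorphic. Hence $u=\max_{|s|=1}|F(s\xi b)|$ is subharmonic.
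\end{proof}

\begin{lem}\label{per}
There is a parameter with $u>M$ at which $m-1$ of the points $c_j$ are periodic.
\end{lem}

\begin{proof}
Suppose that $u>M$ at a parameter where $l\le m-2$ of the $c_j$ are periodic. Take a slice through it on which they stay periodic. Let $x_0$ be a boundary point of the compact set where $u$ attains its maximum on the slice. Then $u$ is not subharmonic near $x_0$.

If the Julia set moved holomorphically near $x_0$, the image of $\partial D_{x_0}$ would be an invariant Jordan curve around $0$ contained in the Julia set, and so would be $\partial D_x$. This contradicts Lemma~\ref{sub}. Therefore the iterates of some $c_j$ do not form a normal family near $x_0$ \cite[Theorem 4.2]{McM}. This $c_j$ is not one of the $l$ periodic ones, and by Montel's theorem it is periodic at parameters arbitrarily close to $x_0$. The lemma follows by induction on $l$.
\end{proof}

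Call a parameter \emph{$T$-marked}, where $1\in T\subset\{1,\dots,m\}$, if $c_1\in\partial D$, if $c_i=f^{n_i}(c_1)$ with some $n_i\ge0$ for each $i\in T$, and if $c_i$ is periodic for each $i\notin T$. After relabeling, Lemma~\ref{per} and Theorem~\ref{bounded} give a $\{1\}$-marked parameter with $u>M$. So the next lemma completes the proof of Key Lemma 1.

\begin{lem}
If there is a $T$-marked parameter with $u>M$, and $j\notin T$, then there is a $(T\cup\{j\})$-marked parameter with $u>M$.
\end{lem}

\begin{proof}
Drop the equation saying that $c_j$ is periodic. The other $m-2$ equations hold on a slice through the given parameter. Let $U$ be the subset of the slice where $c_1\in\partial D$ and $c_j\notin\partial D$. It contains the given parameter.

We claim that $U$ is open. Let $x_0\in U$ and put $z_n(x)=f_x^n(c_1)$. For $x$ near $x_0$ we still have $c_j\notin\partial D_x$. So some $c_i$ with $i\in T$ lies on $\partial D_x$, and hence $z_n(x)\in\partial D_x$ for $n=\max n_i$. Suppose that $z_{n+1}(x)\in\partial D_x$. By Theorem~\ref{bounded}, its preimage in $\partial D_x$ is close to $z_n(x_0)$. The critical points equal to $z_n$ at $x_0$ are the $c_i$ with $i\in T$ and $n_i=n$, and they remain equal to $z_n$ on the slice. So the local degree at $z_n$ does not drop, and $z_n(x)$ is the only preimage of $z_{n+1}(x)$ near $z_n(x_0)$. Thus $z_n(x)\in\partial D_x$. Descending to $n=0$ proves the claim.

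On $\overline U$ we have $c_1\in\partial D$, so $u$ is subharmonic in the interior of $\overline U$. Let $x_1$ be a boundary point, in the slice, of the compact set where $u|\overline U$ is maximal. Then $x_1\in\partial\overline U$. A small disk around $x_1$ on which $u>M$ meets both $U$ and the complement of $\overline U$. It is separated by $\partial\overline U$, so it contains a nondegenerate continuum $E\subset\partial\overline U$. As $E\cap U=\emptyset$, both $c_1$ and $c_j$ lie on $\partial D$ along $E$. The internal angle from $c_1$ to $c_j$ is continuous on $E$, and it is not constant by Theorem~\ref{rigid}. Hence it takes a value $n\alpha$ with $n\ge0$, and there $c_j=f^n(c_1)$.
\end{proof}

\section{Proof of Key Lemma 2}

In this section $\alpha=\theta_N$, $f=f_b$ with $b\in\Pi_\alpha$, and $\Omega=\C\setminus\overline D$.

\subsection{Uniform outer bounds}
The following is the outer part of the pseudo-Siegel bounds, and it is the only part that we use. It is due to Dudko and Lyubich \cite{DL} for quadratic polynomials, and we state it in their form. The extension of the bounds to $d\ge3$ is \cite[Theorem A]{DLZ}. The extremal width of a family of curves is the reciprocal of its extremal length, and $\lambda I$ is the interval concentric with $I$ and $\lambda$ times as long.

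\begin{thm}[\cite{DL,DLZ}]\label{outer}
There are $\lambda\ge3$ and $K_0$, depending only on $d$, with the following property. Suppose that the continued fraction of $\alpha$ ends in $1$'s and that $b\in\Pi_\alpha$. Let $I$ be an interval of length $\beta_k$ with $\lambda\beta_k\le1/2$. Then the curves in $\widehat\C\setminus\overline D$ which join $\phi(I)$ to $\partial D\setminus\phi(\lambda I)$ form a family of extremal width at most $K_0$.
\end{thm}

\subsection{Inverse branches}
For $n\ge1$ and $p\in\Z$ define $G:\R\to\R$ by $G(w(t))=w(t-n\alpha+p)$, and let
$$S=\{t_j+l\alpha:1\le j\le m,\ 1\le l\le n\}+\Z .$$
We call the points of $w(S)$ \emph{singular}. They correspond to the critical values of $f^n$. If $x$ is singular, then $\psi(G(x))$ is a critical point of $f^n$.

\begin{lem}\label{branch}
If an open interval $T$ contains no singular point, then $G|T$ extends to a univalent map $G_T:\HH^-\to\HH^-$. Moreover:
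\begin{itemize}
\item[(1)] on $T$ we have $G'\ge d^{-n}$, and the Schwarzian derivative of $G$ is positive;
\item[(2)] if two such intervals $T_\pm\subset(x-\frac14,x+\frac14)$ lie on different sides of a singular point $x$, then $G_{T_-}$ and $G_{T_+}$ map $\{z\in\HH^-:|z-x|<\frac14\}$ onto disjoint sets.
\end{itemize}
\end{lem}

\begin{proof}
The domain $\Omega$ contains no critical value of $f^n$. So $f^{-n}(\Omega)\subset\Omega$ is a punctured disk around $\infty$, which covers $\Omega$ with degree $d^n$. Lifting gives a univalent extension $G_T$ with $f^n\circ\psi\circ G_T=\psi$ and $G_T(z+d^n)=G_T(z)+1$. In its Nevanlinna representation the linear term is therefore $d^{-n}z$. The measure $\mu$ in that representation is not zero, because $f^{-n}(\Omega)\ne\Omega$. With $I_l=\int(s-x)^{-l}d\mu(s)$ we have on $T$
$$G'=d^{-n}+I_2,\qquad 2G'G'''-3(G'')^2=12\bigl((d^{-n}+I_2)I_4-I_3^2\bigr)>0 .$$
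This proves (1).

If the two images in (2) meet, then $G_{T_-}(z)=G_{T_+}(z')$ with $\psi(z)=\psi(z')$. So $z=z'$, and $G_{T_-}=G_{T_+}$ by uniqueness of lifts. Let $H\subset\HH^-$ be a half-disk whose diameter joins $T_-$ to $T_+$. The images of its semicircle under $\psi\circ G_{T_\pm}$ and of its diameter under $\psi\circ G$ form a closed curve, which $f^n$ maps bijectively onto $\psi(\partial H)$. As $f^n$ is a polynomial, it maps the inside of this curve conformally onto $\psi(H)\subset\Omega$. It is also injective on $\overline D$. Hence $f^n$ is injective near $\psi(G(x))$, a contradiction.
\end{proof}

\subsection{Saddle-node geometry}
A \emph{$k$-block} is an interval of length $L\beta_k$.

\begin{lem}\label{adj}
For $k\ge-1$, adjacent $k$-blocks have comparable images under $w$.
\end{lem}

\begin{proof}
Let $I$ have length $1/2$. A bounded number of the translates $I+l\alpha$, $l\ge0$, cover $\R/\Z$. By Lemma~\ref{branch}(1) with $n=1$, $|w(I)|\ge d^{-l}|w(I+l\alpha)|$. Hence $|w(I)|\ge c$. This proves the lemma when $\lambda\beta_k>1/2$.

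Otherwise let $|I|=\beta_k$, and let $I^\pm$ be the components of $\lambda I\setminus I$. Theorem~\ref{outer} bounds the cross-ratio of the images of the four endpoints on the circle $\R/\Z$. Since $|w(\lambda I)|\le1-c$, this gives $|w(I)|\le C\min|w(I^\pm)|$. Let $J,J'$ be adjacent $k$-blocks. Apply this inequality to the $L$ subintervals of $J$ of length $\beta_k$ in turn, starting next to $J'$. We get $|w(J)|\le(1+C)^L|w(J')|$.
\end{proof}

Fix $k\ge0$, and take $n=Lq_k$ and $p=Lp_k$. In the coordinate $t$ the map $G$ is a shift by one $k$-block. By \eqref{cf}, the Hausdorff distance between $S$ and $\Sigma_k$ is at most $L/q_{k+1}$, and a $(k-1)$-block contains at most $C$ points of $S$.

\begin{lem}\label{crit}
If a $k$-block $J$ and a $(k-1)$-block $I$ both contain a point $s\in S$, then $|w(J)|\asymp|w(I)|$.
\end{lem}

\begin{proof}
Put $\delta=|w(J)|$ and $R=|w(I)|$, and translate so that $w(s)=0$. Lemma~\ref{adj} gives $\delta\le CR$. Suppose that $R/\delta\to\infty$ along a sequence of examples.

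By Lemma~\ref{adj}, $G(x)/x\in[C^{-1},C]$ for $C\delta\le|x|\le cR$, and we may take $cR\le1/4$. This range contains a bounded number of singular points. So it contains a range $r_1<|x|<r_2$ without singular points, with $r_2/r_1\to\infty$. Let $T_\pm$ be its two components. Conjugate $G_{T_\pm}$ by the dilation of ratio $\sqrt{r_1r_2}$ and pass to a limit. We get univalent maps $G_\pm:\HH^-\to\HH^-$ which extend to the half-lines $\R_\pm$, with $G_\pm(x)/x\in[C^{-1},C]$ there. Their images are disjoint, by Lemma~\ref{branch}(2) and Hurwitz's theorem.

On the other hand, the Nevanlinna representation shows that $G_\pm(z)/z$ has a positive limit as $z\to\infty$ nontangentially. So both images contain $-iy$ for all large $y$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Key Lemma 2]
Work in a neighborhood of size $C/q_k$ of a given point. By Lemma~\ref{adj}, the $(k-1)$-blocks there have images of length comparable to one number $R$. We claim that
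\begin{equation}\label{blocks}
|w(J)|\asymp R\,\kappa_k(t)\qquad\text{for each $k$-block $J$ there and each }t\in J .
\end{equation}
If $J$ is within a bounded number of $k$-blocks from $S$, this follows from Lemmas~\ref{adj} and \ref{crit}. Otherwise $J$ lies in a long gap of $S$. Fill the gap with consecutive $k$-blocks, one of which is $J$. The images of the first block, of the last block and of the whole gap all have length comparable to $R$. By Lemma~\ref{branch}(1), $G^{-1}$ has negative Schwarzian derivative on them. Now \eqref{blocks} is Yoccoz's Lemma~\ref{yoccoz}.

Summing \eqref{blocks} gives $|w(J)|\asymp R\,q_{k+1}\nu_k(J)$ for all intervals in the neighborhood with $|J|\ge L/q_{k+1}$. This implies \eqref{SN}.
\end{proof}

\section{Proof of Key Lemma 3}

\subsection{The model}
We will use Koebe's theorem in the following form. If $Y$ is univalent on a half-plane bounded by a horizontal line and commutes with $z\mapsto z+1/q$, then
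\begin{equation}\label{koebe}
|Y'(z)-1|\le\frac2{e^{2\pi qy}-1},
\end{equation}
where $y$ is the distance from $z$ to that line. This follows from the inequality $|\log(\zeta s'(\zeta)/s(\zeta))|\le\log\frac{1+|\zeta|}{1-|\zeta|}$, valid for $s$ univalent on $\D$ with $s(0)=0$.

Put $\rho_k=10/q_k$ and $\HH_k=\{\im z>-\rho_k\}$. Call $k$ \emph{active} if $q_{k+1}\ge10^6q_k$. Active indices are less than $N$. For inactive $k$, all the maps $P_k$, $X_k$, $Y_k$ below are the identity. Let $k$ be active, and put $q=q_k$ and $\eta=100\rho_{k+1}$, so that $q\eta\le10^{-3}$. All maps of index $k$ will commute with $z\mapsto z+1/q$.

Define $P_k$ near $\R$ by $P_k(0)=0$ and
$$P_k'(z)=\frac1{\pi mq}\sum_{j=1}^m\sum_{n\in\Z}\frac{\eta}{(z-t_j-n/q)^2+\eta^2}.$$
On $\R$ we have
\begin{equation}\label{P}
|P_k(t)-t|\le\frac1{q_k},\qquad P_k'\asymp\frac{q_{k+1}}{q_k}\,\kappa_k ,
\end{equation}
and this also holds for inactive $k$. Moreover $P_k'\le1/(2q\eta)$ on $\R$, and $|P_k'(x+iy)-P_k'(x)|\le P_k'(x)/10$ for $|y|\le\rho_{k+1}$, as one sees term by term. So $P_k$ maps the strip $-\rho_{k+1}\le\im z\le0$ univalently into the strip $-1/q<\im z\le0$. Extend it to a quasiconformal homeomorphism of $\overline{\HH^-}$ which is the identity on $\im z\le-\rho_k$. We need no bound on its dilatation.

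In the variable $e^{2\pi iqz}$, $P_k|\R$ is an analytic diffeomorphism of the circle. Conformal welding gives univalent maps $Y_k$ on $\HH$ and $X_k$ on $\HH^-$, onto the two sides of an analytic curve, such that
$$Y_k=X_k\circ P_k\ \text{ on }\R,\qquad X_k(z)-z\to0\ \text{ as }\im z\to-\infty .$$
By \eqref{koebe}, $|X_k'-1|$ and $q|X_k(z)-z|$ are less than $10^{-3}$ for $\im z\le-4/q$. Interpolate linearly between $X_k$ and the identity in the strip $-10/q\le\im z\le-5/q$. This gives a $2$-quasiconformal map $\widehat X_k$ with the same image as $X_k$. Extend $Y_k$ to $\HH^-$ as $\widehat X_k\circ P_k$.

Now $Y_k$ is a homeomorphism of the plane. It is conformal on $\HH_{k+1}$, it is the identity outside $\HH_k$, and for active $k$
\begin{equation}\label{image}
Y_k(\HH_{k+1})\subset\{\im z>-\rho_k/2\}.
\end{equation}
We define
$$\Phi=Y_0\circ Y_1\circ\cdots\circ Y_{N-1},\qquad P=P_0\circ P_1\circ\cdots\circ P_{N-1}.$$
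The map $\Phi$ is conformal on $\HH_N$.

\begin{lem}\label{twoqc}
The map $\Phi\circ P^{-1}$ is $2$-quasiconformal on $\HH^-$.
\end{lem}

\begin{proof}
Let $-\rho_k<\im z<-\rho_{k+1}$. The factors of index greater than $k$ are the identity near $z$. The factors of index $k$ send $z$ into $\HH_k$, and from there on each remaining factor acts conformally. So near $P(z)$ the map $\Phi\circ P^{-1}$ is $\widehat X_k$, composed on both sides with conformal maps. Above $-\rho_N$ and below $-\rho_0$ both $\Phi$ and $P$ are conformal.
\end{proof}

\subsection{Comparison of the weldings}

\begin{lem}\label{modelSN}
The map $P|\R$ has saddle-node geometry.
\end{lem}

\begin{proof}
Write $P=P_{<k}\circ P_k\circ P_{>k}$, and let $J\subset I$ be as in \eqref{SN}. By \eqref{P} and \eqref{cf}, $P_{>k}$ moves points by at most $4/q_{k+1}$. The function $\kappa_k$ changes by a bounded factor over such a distance, and $L\ge10$. So $P_{>k}$ changes $\nu_k(J)$ and $\nu_k(I)$ by bounded factors. Next, $P_k'$ is comparable to a constant multiple of $\kappa_k$. Finally, $P_{<k}$ extends by reflection to a univalent map of the strip $|\im z|<\rho_k$. So it has bounded distortion on $P_k(P_{>k}(I))$, whose length is at most $C/q_k$.
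\end{proof}

\begin{lem}\label{qs}
The map $w\circ P^{-1}$ is quasisymmetric, with a constant independent of $N$ and $b$.
\end{lem}

\begin{proof}
Let $J\subset I$ be intervals with $|P(J)|=|P(I)|/2$. It suffices to show that $|w(J)|\asymp|w(I)|$. Both $w$ and $P$ change the length of an interval by at most $1$, which settles the case $|I|>L$.

Otherwise choose $k\le l$ with $L/q_{k+1}<|I|\le L/q_k$ and $L/q_{l+1}<|J|\le L/q_l$. Take intervals
$$J\subset I_l\subset\dots\subset I_{k+1}\subset I,\qquad |I_j|=L/q_j .$$
We can apply \eqref{SN} to each consecutive pair, for both $w$ and $P$. So $|w(J)|/|w(I)|$ and $|P(J)|/|P(I)|$ agree up to a factor $C^{l-k+1}$. It remains to bound $l-k$. By \eqref{SN}, adjacent intervals of length $L/q_j$ have comparable images under $P$. As $q_{j+4}\ge4q_j$, it follows that $|P(I_{j+4})|\le(1-c)|P(I_j)|$. Since $|P(J)|=|P(I)|/2$, the number $l-k$ is bounded.
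\end{proof}

\begin{proof}[Proof of Key Lemma 3]
Let $V:\HH^-\to\HH^-$ be the Beurling--Ahlfors extension of $w\circ P^{-1}$. It is uniformly quasiconformal and commutes with $z\mapsto z+1$. Define
$$\Psi=\phi\circ\Phi^{-1}\ \text{ on }\Phi(\overline\HH),\qquad
\Psi=\psi\circ V\circ P\circ\Phi^{-1}\ \text{ on }\Phi(\overline{\HH^-}).$$
The two definitions agree on the analytic curve $\Phi(\R)$, and they give a homeomorphism $\C/\Z\to\C^*$. It is conformal on one side of the curve. On the other side it is uniformly quasiconformal by Lemma~\ref{twoqc}.
\end{proof}

\section{Proof of Key Lemma 4}

\subsection{One step}
Put $y_k(z)=\im z+\rho_k$ and $\HH_k'=\{\im z\ge-\rho_k/2\}$. By \eqref{image}, $Y_k(\HH_{k+1}')\subset\HH_k'$. For $0\le y\le\infty$ let
$$\ell_k(y)=1+\log\bigl(1+q_{k+1}\min(y,1/q_k)\bigr).$$

\begin{lem}\label{step}
Let $k<N$, $E_k=Y_k-\mathrm{id}$, $z,z'\in\HH_{k+1}'$ and $y=y_{k+1}(z)$. Then
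\begin{itemize}
\item[(a)] $y\le y_k(Y_k(z))$ and $|Y_k'(z)|\,y\le\frac12\bigl(y+y_k(Y_k(z))\bigr)$;
\item[(b)] $|E_k(z)-E_k(z')|\le C\ell_k(|z-z'|)/q_k$;
\item[(c)] $|E_k(z)|\le C\ell_k(|z-t_j|)/q_k$ for each $j$;
\item[(d)] $\im E_k(z)\ge(c\,\ell_k(y)-C)/q_k$.
\end{itemize}
\end{lem}

\begin{proof}
For inactive $k$ we have $E_k=0$ and $\ell_k\le C$, and everything is clear. Let $k$ be active and $q=q_k$.

(a) The first inequality is Julia's lemma for $Y_k:\HH_{k+1}\to\HH_k$. By \eqref{image} and the Schwarz lemma, $|Y_k'(z)|y\le y_k(Y_k(z))-5/q$. By \eqref{koebe}, $|Y_k'(z)|y\le y+1/q$. Take the average.

(b) Let $R=|z-z'|$. Integrate \eqref{koebe} along the path which goes up by $R$ from $z$, crosses over, and comes down to $z'$. Since $y_{k+1}\ge5/q_{k+1}$ on it, we get the bound $C(1+\log(1+q_{k+1}R))/q$. Integrating instead from $z$ and $z'$ up to $i\infty$, where $E_k$ has a limit, gives the bound $C\ell_k(\infty)/q$.

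(c) Let $z_*=t_j-i\rho_{k+1}/2$. Since $P_k'(t_j)\asymp q_{k+1}/q$, we have $\im P_k(z_*)\le-c/q$ and $|P_k(z_*)-z_*|\le C/q$. By \eqref{koebe} for $X_k$, it follows that $|E_k(z_*)|\le C/q$. Now use (b).

(d) By (a), $\im E_k\ge-\rho_k$, which suffices when $\im z\le\eta$. The function $\im E_k$ is harmonic and bounded, and $\ell_k$ is constant on $[1/q,\infty]$. By the minimum principle it remains to treat $\eta\le\im z\le1/q$.

Let $\mathcal Y$ and $\mathcal X_k$ be the maps $Y_k|\HH$ and $X_k$, written in the variable $\zeta=e^{2\pi iqz}$. Then $\mathcal Y(0)=0$ and $\mathcal X_k(\zeta)\sim\zeta$ at $\infty$. As $mP_k'$ is a sum of Poisson kernels, we have $e^{2\pi imqP_k(t)}=A(e^{2\pi iqt})$ for a Blaschke product $A$ with zeros $e^{2\pi iq(t_j+i\eta)}$, $1\le j\le m$. The functions $A\circ\mathcal Y^{-1}$ and $(\mathcal X_k^{-1})^m$ agree on the welding curve. Together they form a monic polynomial $Q$ of degree $m$, and $Q\circ\mathcal Y=A$.

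A Blaschke factor with zero $a$ differs from its value at $0$ by at most $(1-|a|^2)/(1-|\zeta|)$. So on the disk $\Delta=\{|\zeta|\le e^{-2\pi q\im z}\}$ we have
$$|Q\circ\mathcal Y-Q(0)|=|A-A(0)|\le\sigma,\qquad \sigma=C\eta/\im z .$$
Thus $\mathcal Y(\Delta)$ is covered by the $m$ disks of radius $\sigma^{1/m}$ around the roots of $Q-Q(0)$. It is connected and contains $0$, so $|\mathcal Y|\le2m\sigma^{1/m}$ on $\Delta$. This says that
$$\im Y_k(z)\ge\frac1{2\pi mq}\log\frac{\im z}\eta-\frac Cq ,$$
and (d) follows.
\end{proof}

\subsection{The arithmetic recursion}
For $a>0$ define increasing functions
$$\Lambda_k^a(y)=y+a\,\ell_k(y)/q_k,\qquad \Lambda^a_{k,n}=\Lambda_k^a\circ\cdots\circ\Lambda^a_{n-1},$$
and omit $a$ when $a=1$. The value of $a$ is immaterial in the following sense. For $M\ge1$ we have $\ell_k(My)\le(1+\log M)\ell_k(y)$. Hence, given $a,a'>0$, every sufficiently large $M$ satisfies $\Lambda_k^a(My)\le M\Lambda_k^{a'}(y)$ for all $k$ and $y$. By induction,
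\begin{equation}\label{compare}
\Lambda_{k,n}^a(My)\le M\Lambda_{k,n}^{a'}(y)\qquad\text{for all }k\le n\text{ and }y\ge0 .
\end{equation}
Since $\theta$ is a Brjuno number, the tails $B_n=\sum_{j\ge n}\ell_j(\infty)/q_j$ are finite and tend to $0$. As $\Lambda_n(B_{n+1})\le B_n$, the numbers $\Lambda_{k,n}(B_n)$ decrease with $n$. Put
$$H_k=\lim_{n\to\infty}\Lambda_{k,n}(B_n)\ \ge\ 1/q_k ,$$
and choose $n(k)>k$ such that $\Lambda_{k,n}(B_n)\le2H_k$ for $n=n(k)$.

\begin{lem}\label{herman}
If the sequence $q_kH_k$ is bounded, then $\theta\in\mathcal H$.
\end{lem}

\begin{proof}
We use the notation $x_k$, $e_x$, $\mathcal B$ of \S8. For $y>0$ we have $e_x^{-1}(y)\le xy+\log\min(y,1/x)$. Since $x_k=\beta_k/\beta_{k-1}$, this and \eqref{cf} give
$$\beta_{k-1}\,e_{x_k}^{-1}(y/\beta_k)\le\Lambda_k(y).$$
Also $\beta_{n-1}\mathcal B(x_n)\le B_n$. So for $n=n(k)$,
$$e_{x_{n-1}}\circ\cdots\circ e_{x_k}(4q_kH_k)\ \ge\ e_{x_{n-1}}\circ\cdots\circ e_{x_k}\bigl(\Lambda_{k,n}(B_n)/\beta_{k-1}\bigr)\ \ge\ \mathcal B(x_n).$$
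Now $e_x(y)\ge y+1$. Given $l$, we can therefore choose $k>l$ with $e_{x_{k-1}}\circ\cdots\circ e_{x_l}(0)\ge4q_kH_k$. Together the two inequalities give Herman's condition at the index $l$.
\end{proof}

\subsection{The composition}
For $k\le N$ write $\Phi=\Theta_k\circ\Phi_k$, where
$$\Theta_k=Y_0\circ\cdots\circ Y_{k-1},\qquad \Phi_k=Y_k\circ\cdots\circ Y_{N-1}.$$
Then $\Phi_k(\overline\HH)\subset\HH_k'$. By Lemma~\ref{step}(c),
\begin{equation}\label{move}
|\Phi_k(z)-z|\le CB_k\qquad\text{on }\overline\HH .
\end{equation}
For $k=0$ this is part (1) of Key Lemma 4.

\begin{lem}\label{three}
Let $z,z'\in\HH$ and $k\ge0$. For all $N\ge N_0(k,z)$:
\begin{itemize}
\item[(a)] $|\Phi_k(z)-\Phi_k(z')|\le CH_k$ if $|z-z'|\le B_{n(k)}$;
\item[(b)] $y_k(\Phi_k(z))\ge cH_k$;
\item[(c)] $y_k(\Phi_k(t_j))\le C/q_k$ for each $j$.
\end{itemize}
The constants $C$ and $c$ do not depend on $k$.
\end{lem}

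\begin{proof}
(a) Let $n=n(k)$ and $R_l=|\Phi_l(z)-\Phi_l(z')|$. We have $R_n\le CB_n$ by \eqref{move}, and $R_l\le\Lambda_l^C(R_{l+1})$ by Lemma~\ref{step}(b). So \eqref{compare} gives $R_k\le M\Lambda_{k,n}(B_n)\le2MH_k$.

(b) Put $\sigma_l=\sum_{i\ge l}1/q_i$ and $\tilde y_l(\zeta)=\im\zeta+C_1\sigma_l$, where $C_1\ge10$ is at least the constant $C$ of Lemma~\ref{step}(d). Then $\tilde y_l\asymp y_l$ on $\HH_l'$, and that lemma gives
$$\tilde y_l(Y_l(\zeta))\ge\Lambda_l^c(\tilde y_{l+1}(\zeta))\qquad\text{on }\HH'_{l+1}.$$
Choose $n\ge k$ with $B_n\le\im z$, and let $N\ge n$. Then $\tilde y_n(\Phi_n(z))\ge\im z\ge B_n$. By \eqref{compare},
$$\tilde y_k(\Phi_k(z))\ge\Lambda^c_{k,n}(B_n)\ge M^{-1}\Lambda_{k,n}(B_n)\ge M^{-1}H_k .$$

(c) Let $R_l=|\Phi_l(t_j)-t_j|$. Then $R_N=0$, and $R_l\le\Lambda_l^C(R_{l+1})$ by Lemma~\ref{step}(c). By \eqref{cf}, $\ell_l(\sigma_{l+1})\le3$, that is, $\Lambda_l^{1/3}(\sigma_{l+1})\le\sigma_l$. So \eqref{compare} gives $R_k\le M\sigma_k\le4M/q_k$.
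\end{proof}

\begin{lem}\label{contract}
For every $C_2$ there is a sequence $\gamma_k\to0$, independent of $N$ and $\mathbf t$, such that $|\Theta_k'(\zeta)|\,y_k(\zeta)\le\gamma_k$ for all $\zeta\in\HH_k'$ with $y_k(\zeta)\le C_2B_k$.
\end{lem}

\begin{proof}
For $l\le k$ let $v_l=y_l(Y_l\circ\cdots\circ Y_{k-1}(\zeta))$. By Lemma~\ref{step}(a) and (c), $v_{l+1}\le v_l$ and $5/q_l\le v_l\le C_3B_l$, where $C_3$ depends on $C_2$. Also by Lemma~\ref{step}(a),
$$|\Theta_k'(\zeta)|\,v_k\le v_0\prod_{l<k}\frac{1+v_{l+1}/v_l}2\le C_3B_0\exp\Bigl(-\frac12\sum_{l<k}\Bigl(1-\frac{v_{l+1}}{v_l}\Bigr)\Bigr).$$
Choose $0=l_0<l_1<\cdots$ with $C_3B_{l_{i+1}}\le2/q_{l_i}$. Then $v_{l_{i+1}}\le v_{l_i}/2$, so the terms with $l_i\le l<l_{i+1}$ add up to at least $1/2$. For $k\ge l_i$ the right side is therefore at most $C_3B_0e^{-i/4}$.
\end{proof}

\begin{proof}[Proof of Key Lemma 4(2) and (3)]
Fix $k$ and put $\delta=B_{n(k)}$. Let $z,z'$ be as in (2), and let $N$ be large. By Lemma~\ref{three}(a), the segment from $\Phi_k(z)$ to $\Phi_k(z')$ has length at most $CH_k$. By Lemma~\ref{three}(b) and \eqref{move}, $cH_k\le y_k\le CB_k$ on it. Lemma~\ref{contract} now gives $|\Phi(z)-\Phi(z')|\le C\gamma_k$, which is less than $\varepsilon$ if $k$ is large. This proves (2).

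Suppose that $\theta\notin\mathcal H$. By Lemmas~\ref{herman} and \ref{three}, we can fix $k$ so that
$$y_k(\Phi_k(z))\ge2\,y_k(\Phi_k(t_j))$$
for every $z\in\HH$ and all $N\ge N_0(z)$. Then the hyperbolic disk of radius $\log2$ about $\Phi_k(t_j)$ in $\HH_k$ misses $\Phi_k(z)+\Z$. Its center stays in a compact part of $\HH_k/\Z$. The maps $\Theta_k$ are univalent on $\HH_k$, commute with $z\mapsto z+1$, and move points of $\HH_k'$ by at most $CB_0$. So they lie in a compact family of univalent maps, and the image of that hyperbolic disk contains a disk of fixed radius about $\Phi(t_j)$. This proves (3).
\end{proof}

\section{Appendix}

We list the results quoted above, other than Theorem~\ref{outer}.

For irrational $x\in(0,1)$ put $x_0=x$ and $x_{k+1}=\{1/x_k\}$. The Brjuno function is
$$\mathcal B(x)=\sum_{k\ge0}x_0\cdots x_{k-1}\log\frac1{x_k},$$
and $x$ is a Brjuno number if $\mathcal B(x)<\infty$. Let
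$$e_x(y)=\begin{cases}e^y,& y\le\log x^{-1},\\ x^{-1}(y-\log x^{-1}+1),& y\ge\log x^{-1}.\end{cases}$$
By Yoccoz's characterization \cite[\S2.5]{Yo}, $x\in\mathcal H$ if and only if for every $l\ge0$ there is $n\ge l$ with $e_{x_{n-1}}\circ\cdots\circ e_{x_l}(0)\ge\mathcal B(x_n)$.

\begin{thm}[{\cite{Sh,Zh1}; see \cite[\S2.1]{BCR} for the continuity}]\label{bounded}
Let $\alpha$ be of bounded type and $b_1\cdots b_m\ne0$. Then $\partial D_b$ is a quasicircle which contains a critical point. The homeomorphism $z\mapsto h_b(r(b)z)$ of $\overline\D$ onto $\overline{D_b}$ depends continuously on $b$ in the uniform norm.
\end{thm}

\begin{thm}[{\cite[\S2.1]{BCR}, from a rigidity theorem of Zhang}]\label{rigid}
Let $\alpha$ be of bounded type and $T\subset\{1,\dots,m\}$. Let $Z$ be the set of $[b]$, with $b_1\cdots b_m\neq0$, such that $c_j\in\partial D_b$ for $j\in T$ and $c_j$ is periodic for $j\notin T$. Then every point of $Z$ has a neighborhood in $Z$ in which no other point has the same internal angles between the $c_j$, $j\in T$.
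\end{thm}

\begin{thm}[{\cite{Ri}, \cite[Theorem 3]{ABC}}]\label{radius}
Let $\alpha$ be a Brjuno number. If $\alpha_n\to\alpha$, $\mathcal B(\alpha_n)\to\mathcal B(\alpha)$ and $b^n\to b\ne0$, then $r_{\alpha_n}(b^n)\to r_\alpha(b)$.
\end{thm}

The cited results give the lower bound for the limit. The upper bound follows from the compactness of normalized univalent maps. The theorem applies to constant sequences, and it applies to $\theta_N\to\theta$ because $\mathcal B(\theta_N)\to\mathcal B(\theta)$ by dominated convergence.

\begin{thm}[{\cite[Theorem I]{DLZ}}]\label{brjuno}
If a polynomial of degree at least two has a Siegel disk, then its rotation number is a Brjuno number.
\end{thm}

\begin{thm}[\cite{Gh}, with \cite{Yo}]\label{ghys}
If a fixed Siegel disk of a polynomial is a Jordan domain and its rotation number is in $\mathcal H$, then its boundary contains a critical point.
\end{thm}

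\begin{lem}[{Yoccoz; see \cite[Appendix B]{dFdM}}]\label{yoccoz}
Let $J_1,\dots,J_{n+1}$ be consecutive intervals and $J=J_1\cup\dots\cup J_n$. Suppose that a diffeomorphism with negative Schwarzian derivative on $J$ maps each $J_i$ onto $J_{i+1}$, and that $|J_1|,|J_n|\ge\sigma|J|$. Then $|J_i|$ is comparable to $|J|/\min(i,n+1-i)^2$ for $1\le i\le n$, with constants depending only on $\sigma$.
\end{lem}

\end{document}
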